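# Sharp persistence asymptotics for random polynomials and the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial of even degree $n$ with nondegenerate i.i.d. coefficients of mean zero and finite variance has no real root with probability $(C+o(1))n^{-3/4}$, where $0<C<\infty$. For every mean-zero law in the domain of attraction of the normal law, this probability is regularly varying of index $-3/4$, which proves the conjecture of Poonen and Stoll in full. We obtain corresponding asymptotics for coefficients whose variances are regularly varying of order $\alpha>-1$, and for the heat equation with white noise initial data in every dimension.

## 1. Introduction

Let
$$Q_n(x)=\sum_{i=0}^n a_ix^i$$
have independent mean-zero coefficients, and let $\mathcal N_n$ be its number of real roots. Poonen and Stoll [PSt] conjectured that $\mathbb P(\mathcal N_{2n}=0)=n^{-b+o(1)}$, with a universal $b$, whenever the $a_i$ are i.i.d. and in the domain of attraction of the normal law (see [DPSZ, Section 1.1]). Dembo, Poonen, Shao and Zeitouni [DPSZ] proved this when all moments are finite, with $b=4b_0$. Here, for $\alpha>-1$,
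$$b_\alpha=-\lim_{T\to\infty}\frac1T\log\mathbb P\big(Y^{(\alpha)}_t>0,\ \forall t\in[0,T]\big),$$
and $Y^{(\alpha)}$ is the centered stationary Gaussian process with correlation $\operatorname{sech}(t/2)^{\alpha+1}$. The value $b_0=3/16$ is due to Poplavskyi and Schehr [PSc] and FitzGerald, Tribe and Zaboronski [FTZ].

We study
$$p_J(n)=\mathbb P\big(Q_n(x)>0,\ \forall x\in J\big)$$
for $J=[0,1]$, $(1,\infty)$, $[0,\infty)$ and $\mathbb R$. For these four sets, let $\theta_J=b_\alpha$, $b_0$, $b_\alpha+b_0$ and $2b_\alpha+2b_0$, respectively. When $J=\mathbb R$, degrees are always even.

Dembo and Mukherjee [DM, Theorem 1.3] showed that $p_J(n)=n^{-\theta_J+o(1)}$ for normal coefficients of variance $i^\alpha L(i)$, where $L$ is slowly varying and, if $J=\mathbb R$, satisfies (1.1) below. Ghosal and Mukherjee [GM] extended the exponent for $J=\mathbb R$ to non-normal coefficients of finite variance and all slowly varying $L$.

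These results all leave a factor $n^{o(1)}$ undetermined. Asymptotics up to $1+o(1)$ were obtained in [FTZ] for the power series with i.i.d. normal coefficients, whose real zeros form a Pfaffian process. We obtain this precision for polynomials, without normality or exact solvability.

### 1.1. Sharp asymptotics for random polynomials

Let $a_i=\sqrt{R(i)}\,\xi_i$, where the $\xi_i$ are independent copies of a variable $\xi$ of mean zero and variance one. We assume that $R(i)>0$ for $i\ge0$, that $R(i)=i^\alpha L(i)$ for $i\ge1$ with $\alpha>-1$, and that
$$\lim_{i\to\infty} i\,\Big|\frac{L(i+1)}{L(i)}-1\Big|=0. \tag{1.1}$$
When $J=\mathbb R$ we also exclude a degeneracy, by assuming that for some $c_1>0$,
$$\mathbb P\big(\inf_{J}Q_M>c_1\big)>0\quad\text{for infinitely many }M. \tag{1.2}$$
For the other three sets $J$, (1.2) is automatic.

**Theorem 1.1.** *Under these assumptions the following hold.*

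*(a) If $n\to\infty$ and $n'/n\to\lambda\in(0,\infty)$, then $p_J(n')/p_J(n)\to\lambda^{-\theta_J}$. Moreover, the ratio of $p_J(n)$ to its value for normal $\xi$ has a finite positive limit.*

*(b) If also $\sum_i|L(i+1)/L(i)-1|<\infty$, then for some $C\in(0,\infty)$,*
$$p_J(n)=(C+o(1))\,n^{-\theta_J}.$$

**Remark 1.2.** Condition (1.2) holds for every $\xi$ when $R\equiv1$. Indeed, take all $\xi_i$ close to one positive point of the support, and use $1+x+\dots+x^M\ge(1+x^M)/2$ for even $M$. It holds for every $R$ if the support of $\xi$ contains $0$ or is unbounded above, since $a_0$ and $a_M$ can then dominate. Some such condition is needed: if $\xi=\pm1$, $R(1)=100$ and $R(i)=1$ otherwise, then $Q_n$ always has a root in $(-1/2,1/2)$.

Part (b) fails under (1.1) alone. Take $R(i+1)/R(i)=(1+1/i)^{\alpha+1/k}$ for $n_k\le i<n_{k+1}$. Since $b_{\alpha+1/k}>b_\alpha$ by [DM, Lemma 1.1], a sufficiently fast growing sequence $(n_k)$ gives $\liminf n^{b_\alpha}p_{[0,1]}(n)=0$.

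**Theorem 1.3.** *Let the $a_i$ be i.i.d., nondegenerate and of mean zero.*

*(a) If their variance is finite, then $\mathbb P(\mathcal N_{2n}=0)=(C+o(1))n^{-3/4}$ for some $C\in(0,\infty)$.*

*(b) If their law is in the domain of attraction of the normal law, then $\mathbb P(\mathcal N_{2n}=0)$ is regularly varying of index $-3/4$.*

### 1.2. The heat equation

Let $\phi_d(\mathbf x,t)$ solve the heat equation on $\mathbb R^d$ with white noise initial data. For fixed $\mathbf x$, the process $t\mapsto\phi_d(\mathbf x,e^t)$, normalized to unit variance, has the law of $Y^{(d/2-1)}$ [DM, Section 1.2]. For $\alpha=0$, that is $d=2$, the existence of the constant below follows from [FTZ].

**Theorem 1.4.** *For each $\alpha>-1$ there are $C_\alpha,c\in(0,\infty)$ such that*
$$\mathbb P\big(Y_t^{(\alpha)}>0,\ \forall t\in[0,T]\big)=C_\alpha e^{-b_\alpha T}\big(1+O(e^{-c\sqrt T})\big).$$
*In particular, $\mathbb P(\phi_d(\mathbf x,t)\ne0,\ \forall t\in[1,T])\sim 2C_\alpha T^{-b_\alpha}$, with $\alpha=d/2-1$.*

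### 1.3. A ratio theorem for persistence probabilities

Our main tool says that changes at the two ends of a long sequence of coefficients affect the persistence probability by asymptotically separate factors. We need it for a class of random functions containing both polynomials and their Brownian analogues. From now on $x\neq0$, and "$f>0$" means positivity throughout $J\setminus\{0\}$.

Extend $L$, and so $R$, to $[1,\infty)$ by interpolating $\log L$ linearly. Put $\beta=(\alpha+1)/2$. For $n\le\infty$ and $1\le r<n$, set $d(r)=\min(r,n-r)$, $\sigma(r)=\sqrt{d(r)R(r)}$ and
$$(\tau(r),x(r))=\begin{cases}\big(\beta\log r,\ e^{-1/r}\big),& r\le n/2,\\[2pt] \big(\beta\log\frac n2+\frac12\log\frac n{2d(r)},\ e^{1/d(r)}\big),& r>n/2.\end{cases}$$

A *grid* is a sequence $m_0<\dots<m_N$, with $N\ge10$, such that $\tau(m_1),\dots,\tau(m_{N-1})$ are consecutive integers and the two outer increments of $\tau$ lie in $[1,2)$. Write $d_k,\sigma_k,x_k$ for the values at $m_k$. We require $d_k\ge d_*$, a large constant. The interval $\Delta_j=(m_{j-1},m_j]$ has length of order $d_j$. Define
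$$\mu_k(x)=\sigma_k|x|^{m_k},\qquad \varphi_k(x)=\mu_k(x)\big(|x|^{-h_k}-|x|^{h_k}\big),\qquad h_k=c_0d_k.$$
Here $c_0=c_0(\alpha)>0$ is so small that $h_k$ is less than a third of the length of each adjacent $\Delta_j$.

A *chain* is a sum $Q=B_0+\dots+B_{N+1}$ of independent random functions with the following three properties.

**(C1)** For $1\le j\le N$, the *block* $B_j$ has the form
$$B_j(x)=\int_{\Delta_j}|x|^r\rho(r)\sqrt{R(r)}\,dW_r^{\operatorname{sgn}x}+\sum_{i\in\Delta_j}\sqrt{R(i)}\,\zeta_ix^i .$$
The Brownian motions $W^\pm$ and the centered variables $\zeta_i$ are all independent, and $\rho$ is nonrandom. Each block is either *discrete*, meaning $\rho=0$ and $\zeta_i=\xi_i$, or *Brownian*, meaning $|\rho-1|\le\varepsilon_*$ and $\operatorname{Var}\zeta_i\le\varepsilon_*$ for a small constant $\varepsilon_*$.

**(C2)** The *ends* $B_0,B_{N+1}$ take values in $(-\infty,\infty]$. They satisfy $|B_0|\le X_0\mu_0$ for $|x|\ge x_0$ and $|B_{N+1}|\le X_{N+1}\mu_N$ for $|x|\le x_N$. Here $X_0,X_{N+1}$ are determined by the respective ends and have second moments at most $C_*$.

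**(C3)** Put $F_k=\sum_{j\le k}B_j$, $G_k=\sum_{j>k}B_j$ and
$$\mathcal L_k=\{F_k-\varphi_k>0\},\quad \mathcal R_k=\{G_k+\varphi_k>0\},\quad l_k=\mathbb P(\mathcal L_k),\quad r_k=\mathbb P(\mathcal R_k).$$
Then $l_1,r_{N-1}\ge1/C_*$.

We write $p=\mathbb P(Q>0)$, so that $p\ge l_kr_k$. A *cap* is an end of the form $\rho(m_0)g\mu_0$ or $\rho(m_N)g\mu_N$, with $g$ standard normal and $|\rho-1|\le\varepsilon_*$. A chain is *Gaussian* if it has two caps and only Brownian blocks with $\zeta_i=0$.

The constants $d_*,\varepsilon_*$ are chosen in Section 2 and depend only on $R$ and the law of $\xi$. Constants $C,c$ in estimates for chains may also depend on $C_*$, but never on $n$ or $N$.

**Theorem 1.5.** *Let $Q^{ab}$, $a,b\in\{1,2\}$, be four chains that share $T\ge C$ consecutive blocks, with the same laws and the same $m_k,d_k,\sigma_k,x_k$. Suppose that the law of the sum of the terms preceding these blocks depends only on $a$, and that of the terms following them only on $b$. Then*
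$$\Big|\log\frac{p^{11}p^{22}}{p^{12}p^{21}}\Big|\le Ce^{-c\sqrt T}.$$

### 1.4. Proof outline and scope

An unusually large block influences $D$ neighboring scales with probability at most about $e^{-2D}$. Persistence over $D$ scales has probability at least $ce^{-qD}$, with $q$ strictly less than $2$. This gap lets us decouple the persistence event near any scale. Two independent persistent chains then have, with high probability, a common index $k$ at which $\mathcal L_k\cap\mathcal R_k$ occurs. Exchanging their right parts there gives Theorem 1.5.

For Gaussian chains, scale invariance converts this into sharp asymptotics. We pass to general coefficients by Lindeberg's method, with relative errors that are summable over scales when $\mathbb E\xi^2<\infty$.

Geometric blocks of coefficients are used in [GM], and Cameron–Martin shifts in [DPSZ]. The passage from separation estimates to quasi-multiplicativity is modeled on Kesten's work on arm events [Ke] and Lawler's on intersection exponents [La]. Lemma 2.2 adapts the sprinkling device of percolation theory.

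We do not evaluate the constants $C$, and we do not treat $\alpha\le-1$.

Theorem 1.5 is proved in Section 2. Section 3 proves Theorems 1.1 and 1.3, using three lemmas established in Section 4. Section 5 proves Theorem 1.4.

## 2. Proof of Theorem 1.5

### 2.1. Estimates for single blocks

For $y>0$ write $B_j(\pm y)=\int_{\Delta_j}y^r\,dS_j^\pm(r)$ with $S_j^\pm(m_{j-1})=0$. Put $X_j=C\sigma_j^{-1}\max_\pm\|S_j^\pm\|_\infty$ for a suitable constant $C$. Integration by parts and Doob's inequality give
$$|B_j|\le X_j(\mu_{j-1}+\mu_j),\qquad \mathbb EX_j^2\le C. \tag{2.1}$$
Let $\bar\mu_k=\sum_{|i-k|\le3}\mu_i$. Let $\psi_j(x)$ be the minimum of $\sigma_j|x|^r$ over $r$ in the middle third of $\Delta_j$.

Fix $\varepsilon\in(0,1/4)$, to be specified later. For $k\in\mathbb Z$, set $\omega_j(k)=(1-\varepsilon)|k-j|$ if $k$ is on the side of $j$ facing $n/2$, and $\omega_j(k)=|k-j|/\varepsilon$ otherwise. The side facing $n/2$ is $k\ge j$ if $m_j\le n/2$, and $k\le j$ if not. For this purpose $m_{N+1}=m_N$.

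**Lemma 2.1.** *(a) Let $|i-j|\le3$. Then $\mu_i\le Ce^{-\omega_j(k)}\mu_k$ if $i\le k$ and $|x|\ge x_k$, or if $i\ge k$ and $|x|\le x_k$.*

*(b) For every $A\ge0$ there is $\lambda(A)$ such that*
$$\lambda(A)\min(\psi_j,\mu_{j-1})\ge A\mu_j+\varphi_j,\qquad \lambda(A)\psi_j\ge A\mu_{j-1}-\varphi_{j-1}.$$

*Proof.* (a) By monotonicity we may take $|x|=x_k$. Suppose $m_i\le n/2$; the other case is symmetric. If $m_k\le n/2$, then $\mu_i/\mu_k=(\sigma_i/\sigma_k)e^{1-m_i/m_k}$. By Potter's bounds this is at most $Ce^{-(1-\varepsilon)(k-i)}$ for $k\ge i$, and it decays superexponentially in $i-k$ for $k<i$. If $m_k>n/2$, then
$$\frac{\mu_i}{\mu_k}\le\frac{\sigma_i}{\sigma(n/2)}\cdot\frac{\sigma(n/2)}{\sigma_k}e^{1-n/(2d_k)}.$$
The first factor is at most $Ce^{-(1-\varepsilon)(\tau(n/2)-\tau(m_i))}$, and the rest decays superexponentially in $\tau(m_k)-\tau(n/2)$. When $n/2$ lies between $m_i$ and $m_j$, these bounds are superexponential on both sides. So we may replace $\omega_i$ by $\omega_j$.

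(b) The function $A\mu_j+\varphi_j$ is negative if $|x|^{h_j}>A+1$, and is at most $(A+1)\sigma_j|x|^{m_j-h_j}$ if $|x|\le1$. In the remaining range all monomials involved are comparable. The second inequality is symmetric. ∎

Set $\Xi_k=1+\sum_jX_je^{-\omega_j(k)}$. Then $\Xi_k\asymp\Xi_{k+1}$, and
$$|F_k|\le C\Xi_k\mu_k\ \text{ for }|x|\ge x_k,\qquad |G_k|\le C\Xi_k\mu_k\ \text{ for }|x|\le x_k. \tag{2.2}$$

**Lemma 2.2.** *Let $\delta_j=d_j^{-1/2}$ and $0<\lambda\le c/\delta_j$. A block $B_j$ can be coupled with a function $B_j'$ such that $B_j'\ge B_j+\lambda\psi_j$ except with probability $C\delta_j/\lambda$. The law of $B_j'$ has a density $\mathcal D$ with respect to that of $B_j$, with $\mathbb E\mathcal D(B_j)^2\le e^{C\lambda^2}$. For Brownian blocks all $\lambda>0$ are allowed, and there is no exceptional event.*

*Proof.* For a Brownian block, add the average of $\lambda\sigma_j|x|^r$ over the middle third of $\Delta_j$. This is a Cameron–Martin shift of norm at most $C\lambda$.

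For a discrete block, take independent copies $\xi_i'$, and set
$$U_i=(\xi_i'-\xi_i)_+\mathbf 1\{|\xi_i|,|\xi_i'|\le M\},$$
with $M$ fixed so that $V=\mathbb EU_i^2>0$. Independently for each even $i$ in the middle third, replace $\xi_i$ by $\xi_i'$ with probability $\pi_jU_i$, where $\pi_j=K\lambda/\sqrt{d_j}$. The new variable has density
$$1+\pi_j\mathbf 1\{|v|\le M\}\,\mathbb E[v-\xi;\,|\xi|\le M]$$
at $v$, relative to the old one. This density has second moment at most $1+2\pi_j^2V$, which gives the bound on $\mathcal D$.

Each increment is nonnegative, with mean $\pi_jV$ and variance at most $2M\pi_jV$. For a large constant $K$, Chebyshev's inequality shows that the total increment of the coefficients $a_i$ exceeds $\lambda\sigma_j$, except with probability $C\delta_j/\lambda$. ∎

We use this lemma in the following form. Given $\lambda$ and $K$, call $B_j$ *typical* if, conditionally on $B_j$, the event $\{B_j'\ge B_j+\lambda\psi_j,\ \mathcal D(B_j')\le K\}$ has probability at least $1/2$. By Markov's inequality, $B_j$ is atypical with probability at most $C\delta_j/\lambda+2e^{C\lambda^2}/K$. This is as small as we wish when $K$ and $d_*$ are large. For every nonrandom $f$,
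$$\mathbb P(B_j\text{ typical},\ f+B_j+\lambda\psi_j>0)\le2K\,\mathbb P(f+B_j>0). \tag{2.3}$$

### 2.2. A lower bound with exponent less than two

**Lemma 2.3.** *If $d_*$ is large and $\varepsilon_*$ is small, there is $q\in(1,2)$ such that for $1\le a<b\le N-1$,*
$$p[a,b]:=\mathbb P(\varphi_a+B_{a+1}+\dots+B_b-\varphi_b>0)\ge ce^{-q(b-a)}.$$

*Proof.* We may take $J=\mathbb R$. By independence, $p[a,b]\ge p[a,k]\,p[k,b]$. By (2.1), Lemma 2.1(b) and (2.3), $p[a,a+1]\ge c$.

First consider the limiting model, with $m_k=e^{k/\beta}$, $\sigma_k=e^k$ and $S(r)=\int_0^ru^{\alpha/2}dW_u$, on the half-line $y>0$. Let
$$\Gamma_{ab}(r)=\sigma_a\mathbf 1_{[m_a-h_a,m_a+h_a)}(r)+S((r\vee m_a)\wedge m_b)-S(m_a)-\sigma_b\mathbf 1_{[m_b-h_b,m_b+h_b)}(r).$$
The function whose positivity is in question is $f_{ab}(y)=\int y^r\,d\Gamma_{ab}(r)$. Integration by parts shows that $f_{ab}>0$ on the event
$$E_{ab}=\{0<\Gamma_{ab}(r)<\Gamma_{ab}(\infty)<3\sigma_b\ \text{ for all }r\in[m_a-h_a,m_b+h_b)\}.$$
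This event occurs if $S-S(m_a)$ does the following:

- it stays in $(-\sigma_a,\sigma_a)$ until time $m_a+h_a$, ending above $\sigma_a/2$;
- it then stays in $(0,2\sigma_b)$ until time $m_b-h_b$, ending in $(5\sigma_b/4,7\sigma_b/4)$;
- it then stays in $(\sigma_b,3\sigma_b)$ until time $m_b$, ending above $2\sigma_b$.

The Brownian gambler's ruin estimate therefore gives $\mathbb P(E_{ab})\ge c\sigma_a/\sigma_b=ce^{-(b-a)}$.

Let $E'_k$ be the event that $f_{k,k+1}>0$, that $\Gamma_{k,k+1}\ge0$ outside the middle third of $\Delta_{k+1}$, and that $\Gamma_{k,k+1}<-3\sigma_k$ somewhere in that middle third. By scaling, $\mathbb P(E'_k)$ does not depend on $k$. To see that it is positive, take a path in $E_{k,k+1}$. By compactness and the behavior at $0$ and $\infty$, it satisfies $f_{k,k+1}\ge c(\mu_k+\mu_{k+1})$. Adding a continuous function $w$ supported in the middle third changes $f_{k,k+1}$ by at most $C_k\|w\|_{L^1}(\mu_k+\mu_{k+1})$. A sufficiently narrow, deep dip thus produces a path in $E'_k$. By (2.1), a uniform neighborhood of this path also lies in $E'_k$.

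For $a<k<b-1$, the events $E_{ak}\cap E'_k\cap E_{k+1,b}$ imply $f_{ab}>0$. They are disjoint, because on the $k$th event $\Gamma_{ab}$ takes negative values, and does so only in $\Delta_{k+1}$. Hence
$$\mathbb P(f_{ab}>0)\ge c(b-a-2)e^{-(b-a)}.$$
We can therefore fix $T_0$ and $q\in(1,2)$ such that $\mathbb P(f_{0,T_0}>0)^2>e^{-qT_0}$, both for the given $\alpha$ and for $\alpha=0$.

Now take $T_0$ consecutive blocks below $n/2$. As $d_*\to\infty$ and $\varepsilon_*\to0$, their rescaled paths $S^\pm$ converge to two independent copies of $S$. This follows from Donsker's theorem, applied to the even and odd indices separately. Above $(1-\varepsilon_*)n$ the same holds after reversal, with $\alpha=0$. Positivity is an open condition on the paths, so $p[a,a+T_0]\ge e^{-qT_0}$ in both ranges. Only boundedly many blocks lie in neither range, and supermultiplicativity completes the proof. ∎

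### 2.3. Decoupling near one scale

Put $\kappa=(1-\varepsilon)^{-2}+\varepsilon/(1-\varepsilon)$, and now fix $\varepsilon$ so that $q_1:=(q+3\varepsilon)\kappa<2$.

**Lemma 2.4.** *(a) For $0\le k\le N$ and $t,v\ge1$,*
$$\mathbb P(Q+t\bar\mu_k>0,\ \Xi_k\ge v)\le Ct^{q_1}v^{-c}p.$$
*For Gaussian chains, the bound $Ct^Cv^{-2}p$ also holds.*

*(b) If $1\le D\le k\le N-1$ and $H$ is an event determined by $B_0,\dots,B_{k-D}$, then*
$$\mathbb P(H,\ Q>0)\le C\,\mathbb P(H\cap\mathcal L_k)\,r_k+Ce^{-cD}p.$$

*Proof.* The cases $k=0,N$ of (a) follow from $k=1,N-1$, so assume $1\le k\le N-1$. Let $\gamma=q+3\varepsilon$. For a large constant $\Lambda$, define the *shadow* of $B_j$ to be
$$I_j=\{i\in\mathbb Z:\ X_j>\Lambda e^{(1-\varepsilon)\omega_j(i)}\},$$
enlarged to contain $j-1$ and $j$ if $B_j$ is an atypical block. Typicality refers to $\lambda=\lambda(A)$, where $A$ is a sufficiently large multiple of $\Lambda$.

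The shadows are independent intervals, and $j\in I_j$ whenever $I_j$ is nonempty. Before enlargement, a nonempty shadow has size at most $1+\kappa\log(X_j/\Lambda)$. Since $\gamma\kappa<2$, choosing first $\Lambda$ and then $K,d_*$ large gives
$$\mathbb Ee^{\gamma|I_j|}\le e^{\varepsilon}\quad(1\le j\le N).$$
For the two ends this expectation is at most $C$. We also introduce the nonrandom shadow
$$I_*=\{i:\ |i-k|\le3\text{ or }\omega_k(i)\le\log t\},$$
which has size at most $7+\kappa\log t$.

Let $a<k<b$ be the integers nearest to $k$ that lie in no shadow. A shadow meeting $(a,b)$ is contained in $(a,b)$, so
$$\sum_{a<j<b}|I_j|\ge b-a-1-|I_*|. \tag{2.4}$$
For fixed $a,b$, the event (2.4) depends only on the $B_j$ with $a<j<b$. Its probability is at most $Ct^{\gamma\kappa}e^{-(\gamma-\varepsilon)(b-a)}$.

Suppose that $Q+t\bar\mu_k>0$ and $a\ge1$. As $a$ is in no shadow, $\Xi_a\le C\Lambda$, and $t\bar\mu_k\le C\mu_a$ for $|x|\le x_a$. Apply (2.2) to $F_a$ when $|x|\ge x_a$, and use $F_a>-G_a-t\bar\mu_k$ when $|x|\le x_a$. This shows that the event
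$$Z_a^-=\{F_a+A\mu_a>0,\ B_a\text{ typical}\}$$
occurs. Similarly, if $b\le N-1$, then $Z_b^+=\{G_b+A\mu_b>0,\ B_{b+1}\text{ typical}\}$ occurs. Let $Z_a^-$ for $a\le0$, and $Z_b^+$ for $b\ge N$, be the sure event.

By Lemma 2.1(b) and (2.3), $\mathbb P(Z_a^-)\le2Kl_a$ for $a\ge1$, and $\mathbb P(Z_b^+)\le2Kr_b$ for $b\le N-1$. Moreover, $l_k\ge l_a\,p[a,k]$ and $r_k\ge p[k,b]\,r_b$. With Lemma 2.3 and (C3) we obtain, for all $a<k<b$,
$$\mathbb P(Z_a^-)\le Ce^{q(k-a)}l_k,\qquad \mathbb P(Z_b^+)\le Ce^{q(b-k)}r_k.$$
The events $Z_a^-$, (2.4) and $Z_b^+$ are independent. So a given pair $(a,b)$ contributes at most
$$Ct^{\gamma\kappa}e^{-(\gamma-q-\varepsilon)(b-a)}\,l_kr_k \tag{2.5}$$
to $\mathbb P(Q+t\bar\mu_k>0)$.

The indices $j\notin(a,b)$ contribute at most $C\Lambda$ to $\Xi_k$, and $X_j\le\Lambda e^{b-a}$ for the others. Hence $\Xi_k\le Ce^{b-a}$. Summing (2.5) over $b-a\ge\log v-C$ proves the first bound in (a). In a Gaussian chain the $X_j$ have bounded moments of every order, so we may instead take $\gamma=q+3$. This gives the second bound.

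For (b), take $t=1$. The pairs with $a\le k-D$ contribute at most $Ce^{-cD}p$. If $a>k-D$, then $H$ does not involve $B_a$. The same argument then gives $\mathbb P(H\cap Z_a^-)\le Ce^{q(k-a)}\mathbb P(H\cap\mathcal L_k)$, and we sum as before. ∎

The *window* at $k$ consists of the blocks and caps $B_j$ with $|j-k|\le2$. Let $\bar X_k$ be one plus the sum of their $X_j$, and let $Q^{\rm out}$ be $Q$ with these terms removed. Since $\bar X_k\le C$ with probability at least $1/2$, Lemma 2.4(a) gives, for $t\geq1$,
$$\mathbb P(Q^{\rm out}+t\bar\mu_k>0)\le Ct^{q_1}p,\qquad \mathbb P(Q+t\bar\mu_k>0\mid\text{window})\le C(t+\bar X_k)^{q_1}p. \tag{2.6}$$

**Lemma 2.5.** *Let $M_k=\inf_{J\setminus\{0\}}Q/\mu_k$. Suppose that $1\le k\le N-1$, or that $k\in\{0,N\}$ and the corresponding end is a cap. Then for $0<\eta\le1$,*
$$\mathbb P(|M_k|\le\eta)\le C(\eta+\delta_k)^cp.$$

*Proof.* We first show that, given everything outside the window, the probability is at most $C(\eta+\sqrt{\delta_k})$. At a cap this follows from the bounded density of $g$.

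Otherwise, let $M^-$ and $M^+$ be the infima over $|x|\le1$ and $|x|\ge1$. We may assume that $\lambda=3\eta+\sqrt{\delta_k}$ is small. As $\psi_k\ge\mu_k$ for $|x|\le1$, replacing $B_k$ by $B_k'$ raises $M^-$ by more than $2\eta$, except with probability $C\sqrt{\delta_k}$. It changes the law by at most $C\lambda$ in total variation. So the conditional probability of $|M^-|\le\eta$ is at most $C\lambda$. For $M^+$, use block $k+1$ in the same way.

Now split according to whether $\bar X_k\le t$. By (2.6),
$$\mathbb P(|M_k|\le\eta)\le Cp\Big(t^{q_1}(\eta+\sqrt{\delta_k})+\mathbb E[\bar X_k^{q_1};\bar X_k>t]\Big).$$
The expectation is $O(t^{-c})$. Optimizing over $t$ proves the lemma. ∎

### 2.4. Exchanging right parts

Let $D=\lfloor\sqrt T\rfloor$, and let $k$ lie in the middle third of the shared blocks. Put $k'=k+D$ and $k''=k+2D$, so that $d_{k'}\ge e^{cT}$. For any of the four chains, define
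$$H_k=\mathcal L_k\cap\{\varphi_k+B_{k+1}+\dots+B_{k''}>0\ \text{ for }x\in J,\ 0<|x|\le x_{k'}\}.$$
We claim that
$$\mathbb P\big((H_k\cap\{Q>0\})\,\triangle\,(\mathcal L_k\cap\mathcal R_k)\big)\le Ce^{-cD}p. \tag{2.7}$$

Both events imply $Q>0$, so by Lemma 2.4(a) we may assume $\Xi_k,\Xi_{k''}\le e^{D/4}$. With $\eta=Ce^{-D/4}$, Lemma 2.1(a) and (2.2) then give
$$|G_{k''}|\le\eta\mu_{k'}\ \text{ for }|x|\le x_{k'},\qquad |F_k-\varphi_k|\le\eta\mu_{k'}\ \text{ for }|x|\ge x_{k'}.$$
Let $M=\inf_{J\setminus\{0\}}(G_k+\varphi_k)/\mu_{k'}$. On $H_k\cap\{Q>0\}$ these bounds imply $M\ge-\eta$. On $\mathcal L_k\setminus H_k$ they imply $M\le\eta$. The remaining part of the symmetric difference is thus contained in $\mathcal L_k\cap\{|M|\le\eta\}$.

The function $G_k+\varphi_k$ is itself a chain, with left end $\varphi_k+B_{k+1}$; property (C3) follows from Lemma 2.3. By independence and Lemma 2.5, $\mathbb P(\mathcal L_k,|M|\le\eta)\le Ce^{-cD}l_kr_k$. This proves (2.7).

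Choose indices $k_1<\dots<k_\ell$ in the middle third, spaced $3D$ apart, with $\ell\asymp\sqrt T$. Take $Q^{11}$ and $Q^{22}$ independent. Let $O_i$ be the event that there is no $j\le i$ for which $H_{k_j}$ occurs in both chains. Define
$$u_i=\mathbb P(O_i,\ Q^{11}>0,\ Q^{22}>0),\qquad f_i=\mathbb P(O_{i-1},\ \mathcal L_{k_i}\text{ occurs in both chains})\,r^1_{k_i}r^2_{k_i},$$
where $r_k^b$ refers to the right part $b$. The event $O_{i-1}$ depends only on terms with index at most $k_i-D$. So (2.7) gives
$$u_{i-1}-u_i=f_i+O(e^{-cD}u_0).$$
Apply Lemma 2.4(b) to each chain in turn, conditionally on the other. This gives $u_{i-1}\le Cf_i+Ce^{-cD}u_0$. Hence $u_i\le(1-c)u_{i-1}+Ce^{-cD}u_0$, and so $u_\ell\le Ce^{-c\sqrt T}u_0$. Summing over $i$,
$$\sum_{i\le\ell}f_i=\big(1+O(e^{-c\sqrt T})\big)\,p^{11}p^{22}.$$
The numbers $f_i$ are the same for the pair $Q^{12},Q^{21}$. This proves Theorem 1.5. ∎

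## 3. Proofs of Theorems 1.1 and 1.3

For $s<u$ in $(0,n)$, and independent standard normal $g,g'$, let
$$p_n(s,u)=\mathbb P\Big(g\sigma(s)|x|^s+\sum_{s<i\le u}a_ix^i+g'\sigma(u)|x|^u>0\Big).$$
We write $u=n$ when the right cap is omitted. We write $s=0$ when the left cap is omitted and the sum starts at $i=0$; in that case, if $0\in J$, we also condition on $a_0>0$. Thus $p_J(n)$ is a constant multiple of $p_n(0,n)$. Let $P_n(s,u)$ be the persistence probability of the Gaussian chain with $m_0=s$, $m_N=u$ and $\rho\equiv1$.

The following three lemmas are proved in Section 4.

**Lemma 3.1.** *Caps satisfy (C2) and (C3) with a uniform constant $C_*$. So do the two uncapped ends of $Q_n$, for suitable fixed values of $m_0$ and $n-m_N$ and all large $n$.*

**Lemma 3.2.** *For a Gaussian chain, let $V$ be the total variation of $\rho$ on $[m_0,m_N]$. If $V\le c$, then $|\log p-\log P_n(m_0,m_N)|\le CV$.*

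**Lemma 3.3.** $\displaystyle\lim_{s,t\to\infty}\limsup_{n\to\infty}\Big|\log\frac{p_n(s,n-t)}{P_n(s,n-t)}\Big|=0.$

### 3.1. The scale-invariant model

When $L\equiv1$, Brownian scaling shows that $P_n(s,u)=\Pi(s/n,u/n)$ for a function $\Pi$. We show that there are $\theta_1,\theta_2$ and $C_\Pi\in(0,\infty)$, depending only on $\alpha$ and $J$, such that
$$\Pi(s,1-t)\sim C_\Pi\,s^{\theta_1}t^{\theta_2}\qquad(s,t\to0). \tag{3.1}$$

We use an elementary fact. Let $\Psi$ be measurable, and put $\nabla_h\Psi(T)=\Psi(T+h)-\Psi(T)$. Suppose that $|\nabla_h\Psi(T)-\nabla_h\Psi(T')|\le Ce^{-c\sqrt T}$ for $h\in[0,1]$ and large $T\le T'\le2T$. Then for some $\theta$, uniformly in $h\in[0,1]$,
$$\nabla_h\Psi(T)=-\theta h+O(e^{-c\sqrt T}). \tag{3.2}$$
Indeed, summing over dyadic $T$ gives convergence at this rate. The limit is measurable and additive in $h$, hence linear.

Let $\Phi(y,z)=\log\Pi(e^{-y},1-e^{-z})$ for large $y,z$. By scaling, $\Psi_1(T)=\log\Pi(s,se^T)$ does not depend on $s\le e^{-T}/2$. For $T\in[y/4,y/2]$, apply Theorem 1.5 with left caps at $e^{-y-h}$ and $e^{-y}$, and right caps at $e^{T-y}$ and $1-e^{-z}$. Uniformly in $z$,
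$$\Phi(y+h,z)-\Phi(y,z)=\nabla_h\Psi_1(T)+O(e^{-c\sqrt y}).$$
The left side does not depend on $T$, so (3.2) applies to $\Psi_1$. The left side therefore equals $-\theta_1h+O(e^{-c\sqrt y})$.

For increments in $z$, argue symmetrically, with an auxiliary left cap at $1-e^{T-z}$, where $T\in[z/4,z/2]$. On $[1-e^{T-z},1]$ the weight $r^{\alpha/2}$ has variation $O(e^{-z/2})$. By Lemma 3.2 we may replace it by $1$, and the resulting model is invariant under scaling about $r=1$. Thus, uniformly in $y$,
$$\Phi(y,z+h)-\Phi(y,z)=-\theta_2h+O(e^{-c\sqrt z}).$$
Both errors are summable over unit steps. Hence $\Phi(y,z)+\theta_1y+\theta_2z$ has a finite limit as $y,z\to\infty$, which is (3.1).

### 3.2. Proof of Theorem 1.1

Fix large integers $s,t$. We first show that $\log[p_n(0,n)/p_n(s,n-t)]$ has a finite limit.

For $n'\ge n$, the chains defining $p_n(0,n)$, $p_n(s,n)$, $p_{n'}(0,n')$ and $p_{n'}(s,n')$ share order $\log(n/s)$ blocks. By Theorem 1.5, the sequence $\log[p_n(0,n)/p_n(s,n)]$ is Cauchy.

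For an integer $t'\gg t$, the same theorem gives
$$\log\frac{p_n(s,n)}{p_n(s,n-t)}=\log\frac{p_n(n-t',n)}{p_n(n-t',n-t)}+O\big(e^{-c\sqrt{\log(t'/t)}}\big).$$
For fixed $t,t'$, both probabilities on the right are bounded below, by (C3) and Lemma 2.3. They also converge. Indeed, after division by $\sigma(n-t')|x|^{n-t'}$, each event has the form $\{g+U_n>0\}$. On each half-line, $U_n$ is a polynomial in $|x|$ whose coefficients are fixed random variables times factors tending to one, or a sum of two such terms at the cap. Almost surely its degree does not drop in the limit. So $\inf_JU_n$ converges in law in $[-\infty,\infty)$, while $g$ is independent and has no atoms. Letting $t'\to\infty$ shows that the left side is Cauchy too.

Combining this with Lemma 3.3, we find constants $A_{s,t}$ such that
$$\lim_{s,t\to\infty}\limsup_{n\to\infty}\big|\log p_J(n)-\log P_n(s,n-t)-A_{s,t}\big|=0. \tag{3.3}$$
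Since $P_n$ does not involve $\xi$, this proves the second assertion of (a).

Under the hypothesis of (b), the variation of $\log L$ on $[s,\infty)$ tends to zero as $s\to\infty$. Apply Lemma 3.2 in the model $L\equiv1$, with $\rho(r)=\sqrt{L(r)/L(s)}$. It shows that (3.3) remains true with $\Pi(s/n,1-t/n)$ in place of $P_n(s,n-t)$. By (3.1), $\log p_J(n)+(\theta_1+\theta_2)\log n$ is then a Cauchy sequence. Taking $\xi$ normal and $L\equiv1$, [DM, Theorem 1.3] identifies $\theta_1+\theta_2=\theta_J$. This proves (b).

Finally, assume only (1.1), and let $n'/n\to\lambda\ge1$. By Theorem 1.5, for small fixed $\eta$ and large $n$,
$$\frac{P_{n'}(s,n'-t)}{P_n(s,n-t)}=\big(1+O(e^{-c\sqrt{\log(1/\eta)}})\big)\frac{P_{n'}(\eta n,n'-t)}{P_n(\eta n,n-t)}.$$
By (1.1), the variation of $\log L$ on $[\eta n,2\lambda n]$ tends to zero. So by Lemma 3.2 the last ratio is asymptotic to
$$\frac{\Pi(\eta n/n',1-t/n')}{\Pi(\eta,1-t/n)}.$$
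Let $n\to\infty$ and then $\eta\to0$. By (3.1), $P_{n'}(s,n'-t)/P_n(s,n-t)\to\lambda^{-\theta_J}$, and (3.3) completes the proof of (a). ∎

### 3.3. Proof of Theorem 1.3

The probability $\mathbb P(\mathcal N_n=0)$ is the sum of $p_{\mathbb R}(n)$ for $\xi$ and for $-\xi$. Part (a) thus follows from Theorem 1.1(b), Remark 1.2 and $4b_0=3/4$.

For (b), let $R\equiv1$ and $a_i=\xi_i$. The function $\mathbb E[\xi^2;|\xi|\le u]$ is slowly varying. There is a norming function $\nu$, regularly varying of index $1/2$, with $d\,\mathbb E[\xi^2;|\xi|\le\nu(d)]\sim\nu(d)^2$. Redefine $\sigma(r)=\nu(d(r))$, and consider only chains with discrete blocks. Section 2 then needs the following changes.

1. Lemma 2.1 uses only Potter's bounds, and Lemma 2.3 uses Donsker's theorem. Both remain available.

2. For each $s\in(1,2)$ we have $\mathbb EX_j^s\le C$. To see this, truncate at $\sigma_j$. Doob's inequality handles the bounded part. For the rest use the Doob and von Bahr–Esseen inequalities, together with the Karamata bound $d_j\mathbb E[|\xi|^s;|\xi|>\sigma_j]\le C\sigma_j^s$. One moment of order $s>q_1$, for blocks and ends, suffices in Lemmas 2.4 and 2.5.

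3. In Lemma 2.2 take $M=\delta_j\sigma_j$ and $\pi_j=K\lambda/\sigma_j$. Here $\delta_j\to0$ as $d_j\to\infty$, so slowly that $V\asymp\sigma_j^2/d_j$. The proof is unchanged.

Theorem 1.5 therefore holds with an additional error $C\sqrt T\max_k\delta_k^c$, the maximum being over the shared blocks. The proof of Lemma 3.1 also applies, with $M/\nu(M)\to\infty$ in place of $\sqrt M$.

Let $n'/n\to\lambda\ge1$ along even integers, and let $s\sim\eta n$ be a half-integer. Apply the ratio theorem at the left end, and then again after reversing the order of the coefficients. We obtain
$$\log\frac{p_{\mathbb R}(n')}{p_{\mathbb R}(n)}=\log\frac{p_{n'}(s,n'-s)}{p_n(s,n-s)}+O\big(e^{-c\sqrt{\log(1/\eta)}}\big)+o(1).$$
By (2.1), a uniformly small change of the normalized partial sum paths is dominated by small shifts of the two cap variables. The conditional persistence probability is thus a continuous functional of these paths. By Donsker's theorem, the ratio on the right tends to $\Pi(\eta/\lambda,1-\eta/\lambda)/\Pi(\eta,1-\eta)$. By (3.1), this tends to $\lambda^{-3/4}$ as $\eta\to0$. ∎

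## 4. Proofs of Lemmas 3.1–3.3

**Proof of Lemma 3.1.** Property (C2) is immediate in all cases. For a left cap, $\mathcal L_1$ occurs when $X_1\le C$ and $g$ is large, by (2.1) and Lemma 2.1(b). A right cap is symmetric.

For the uncapped left end, take $m_0=M$ large and as in (1.2). With positive probability the variables in $\Delta_1$ satisfy three conditions: $|\xi_i|\le C$ for all $i$; $\xi_i\ge c$ for even $i$; and each odd-indexed $a_i$ has sign opposite to the sum of the preceding odd-indexed ones in $\Delta_1$. The partial sums over odd indices are then $O(\sqrt{R(M)})$, so
$$B_1(x)\ge c\sqrt{R(M)}\sum_{i\in\Delta_1,\ i\text{ even}}|x|^i-C\sqrt{R(M)}\,\big(|x|^{m_0}+|x|^{m_1}\big).$$
For large $M$, half of the first term is at least $c\sqrt M\psi_1\ge\varphi_1$. There is $y<1$, independent of $M$, such that the other half dominates the negative term for $y\le|x|\le1/y$. For $|x|>1/y$, the negative term is dominated by $-\varphi_1$. For $|x|<y$, its size is at most $C\sqrt{R(M)}\,y^M<c_1$. Hence $B_1-\varphi_1\ge-c_1$ everywhere, and (1.2) gives $l_1>0$. This probability does not depend on $n$.

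At the right end, each fixed coefficient of $x^nQ_n(1/x)/\sqrt{R(n)}$ is $(1+o(1))\xi_{n-i}$. Take $m_N=n-M-1$ with $M$ large and even. The same argument then applies, uniformly in large $n$, using the case $R\equiv1$ of Remark 1.2. ∎

For the next two proofs, call $f(\pm y)=\int y^rf^\pm(r)\,dr$ a *shift* if $f^\pm$ are supported on Brownian blocks. Set
$$\|f\|^2=\sum_\pm\int \frac{f^\pm(r)^2}{\rho(r)^2R(r)}\,dr.$$
Then $Q=Q^\circ+gf/\|f\|$, where $g$ is a standard normal Wiener integral independent of $Q^\circ$.

**Proof of Lemma 3.2.** We first show that in a Gaussian chain, for $0\le k\le N$ and $\eta>0$,
$$\mathbb P(Q>0,\ M_k\le\eta\,\Xi_k)\le C\eta p. \tag{4.1}$$
We can write $Q=Q^\circ+g\chi$ with $c\mu_k\le\chi\le C\bar\mu_k$. For $k\in\{0,N\}$ use the cap. Otherwise use the shift $\sigma_kd_k^{-1}\int_{m_{k-1}}^{m_{k+1}}|x|^rdr$, whose norm is of order one. Let $\Xi^\circ$ be the value of $\Xi_k$ at $g=0$, so that $|\Xi_k-\Xi^\circ|\le C|g|$. Restricting to $|g|\le1$ in Lemma 2.4(a) gives
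$$\mathbb P(Q^\circ+Ct\bar\mu_k>0,\ \Xi^\circ\ge v)\le Ct^Cv^{-2}p.$$
Split the event in (4.1) according to $|g|\in[t-1,t)$ and $\Xi^\circ\in[v,2v)$, with $t\in\mathbb N$ and $v$ dyadic. Given $Q^\circ$ and $\Xi^\circ$, the inequalities $0\le M_k\le C\eta vt$ confine $g$ to an interval of length $C\eta vt$. The total probability is therefore at most
$$Cp\sum_{t,v}\eta vt\,e^{-(t-1)^2/2}\,t^Cv^{-2}\le C\eta p.$$

Now let $Q^j$ be the chain with weight $\rho(r\vee m_j)$, and let $p^j$ be its persistence probability. Then $p^0=p$ and $p^N=P_n(m_0,m_N)$. Let $V_j$ be the variation of $\rho$ on $[m_{j-1},m_j]$.

The weights of $Q^{j-1}$ and $Q^j$ agree for $r\ge m_j$. For $r\le m_{j-1}$ their ratio is the constant $\rho(m_{j-1})/\rho(m_j)=1+O(V_j)$. Using (2.2), and integrating by parts on $\Delta_j$, we see that $CV_j\Xi_j(\mu_{j-1}+\mu_j)$ bounds both
$$|Q^{j-1}-Q^j|\ \text{ for }|x|\ge x_j\qquad\text{and}\qquad\Big|\frac{\rho(m_j)}{\rho(m_{j-1})}Q^{j-1}-Q^j\Big|\ \text{ for }|x|\le x_j.$$
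Here $\Xi_j$ may be computed in either chain. So if exactly one of the two chains is positive, that chain satisfies $\min(M_{j-1},M_j)\le CV_j\Xi_j$. By (4.1),
$$|p^j-p^{j-1}|\le CV_j\max(p^j,p^{j-1}).$$
Summing the logarithmic increments proves the lemma. ∎

**Proof of Lemma 3.3.** We transform the capped discrete chain into a Gaussian chain in three steps. Below, $o(1)$ refers to $s,t\to\infty$, uniformly in large $n$. Since $d_j$ changes geometrically along each half of the grid, $\sum_jd_j^{-c}=o(1)$.

We shall use the following comparison. Suppose that two capped chains differ only in block $j$. Suppose also that the two blocks can be coupled to differ by at most $\eta(\mu_{j-1}+\mu_j)$, except with probability $\eta$. Then
$$|p-\tilde p|\le C(\eta+\delta_j)^c\max(p,\tilde p). \tag{4.2}$$
Indeed, (2.6) and Hölder's inequality control the exceptional event. Off that event, apply Lemma 2.5 at $j-1$ and at $j$.

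*Step 1: small values.* In block $j$, write $d=d_j$. Let $y_i$ be the centered version of $\xi_i\mathbf 1\{|\xi_i|>d^{1/4}\}$; the centering constant is at most $d^{-1/4}$ in absolute value. Let $u_i=\xi_i$ if $|\xi_i|\le d^{1/4}$. Otherwise let $u_i$ be a fresh sample of $\xi$ conditioned on $|\xi|\le d^{1/4}$. Then $u_i$ and $y_i$ are independent. The variable $\xi_i-y_i-(u_i-\mathbb Eu_i)$ is centered with variance $O(d^{-1/2})$, and
$$\rho_j^2:=\operatorname{Var}u_i=\mathbb E[\xi^2;|\xi|\le d^{1/4}]+O(d^{-1/2}).$$

By Sakhanenko's theorem [Sa], independent centered variables $Z_i$ can be coupled with independent centered normal variables $Z_i'$ of the same variances so that
$$\mathbb E\max_k\Big|\sum_{i\le k}(Z_i-Z_i')\Big|^3\le C\sum_i\mathbb E|Z_i|^3.$$
Apply this to $Z_i=\sqrt{R(i)}(u_i-\mathbb Eu_i)/\sigma_j$, separately for even and odd $i$. The right side is $O(d^{-1/4})$. Sums of $R(i)$ over either parity in a subinterval of $\Delta_j$ differ from $\frac12\int R$ by $O(R(m_j))$.

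Together with Kolmogorov's inequality and the Brownian modulus of continuity, this couples $B_j$ to the Brownian block with $\rho=\rho_j$ and $\zeta_i=y_i$, with $\eta=d^{-c}$. By (4.2), replacing all blocks in this way changes $\log p$ by $o(1)$.

Since $\operatorname{Var}y_i=o(1)$, (4.2) also lets us delete the $y_i$ from the four blocks $j=1,2,N-1,N$, at a further cost $o(1)$.

*Step 2: smoothness in one coefficient.* Consider a chain of Brownian blocks in which $\zeta_i=0$ for a given $i\in\Delta_j$, where $3\le j\le N-2$. Put
$$H(z)=\mathbb P(Q+z\sigma_jx^i>0),$$
so that $H(0)=p$. We claim that there are $H_1,H_2=O(p)$ such that, for all $z$,
$$H(z)\le C(1+|z|)^{q_1}p,\qquad |H(z)-p-H_1z-H_2z^2|\le C|z|^{5/2}p. \tag{4.3}$$
The first bound follows from Lemma 2.4(a).

For the second, let $f$ be a shift supported in the window at $j$, and let $f_0$ be nonrandom. Differentiating the normal density gives
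$$\frac{d^m}{dz^m}\mathbb P(Q+f_0+zf>0)=\|f\|^m\,\mathbb E[\mathrm{He}_m(g);\,Q+f_0+zf>0],$$
where $\mathrm{He}_m$ is the Hermite polynomial. By (2.6) and Hölder's inequality, for $m\le3$,
$$\Big|\frac{d^m}{dz^m}\mathbb P(Q+f_0+zf>0)\Big|\le C\|f\|^mp\qquad\text{whenever }|f_0+zf|\le C\bar\mu_j. \tag{4.4}$$

The monomial $x^i$ is not a shift, so we approximate it by one. Fix a bounded function $\mathcal K$ on $[0,1]$ with integral one and vanishing moments of orders $1,\dots,7$. For $\eta\le1/2$ let
$$f_\eta(x)=\sigma_jx^i\int_0^1\mathcal K(u)|x|^{\pm\eta|\Delta_j|u}\,du,$$
with the sign chosen to keep the exponents in $\Delta_j$. This is a shift with $\|f_\eta\|\le C\eta^{-1/2}$ and $|f_\eta|\le C\bar\mu_j$. By Taylor's formula,
$$|f_\eta-\sigma_jx^i|\le C\eta^8\big|d_j\log|x|\big|^8(\mu_{j-1}+\mu_j)\le C\eta^8(\mu_{j-2}+\mu_{j+1})\le C\eta^8\chi.$$
Here $\chi=\sigma_jd_j^{-1}\int_{m_{j-3}}^{m_{j+2}}|x|^rdr$ is a shift with $\|\chi\|\le C$ and $\chi\le C\bar\mu_j$.

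By (4.4) with $f=\chi$ and $m=1$, $H(z)$ differs from $\mathbb P(Q+zf_\eta>0)$ by $O(\eta^8p)$ for $|z|\le1$. By (4.4) with $f=f_\eta$ and $m=3$, the latter function has third derivative $O(\eta^{-3/2}p)$.

Take $\eta=\delta^{1/3}$. For each $\delta\le1/8$ we get a quadratic polynomial $T_\delta$ with $|H-T_\delta|\le C\delta^{5/2}p$ on $[-\delta,\delta]$. The coefficient of $z^m$ in $T_\delta-T_{\delta/2}$ is then $O(\delta^{5/2-m}p)$. As in Campanato's characterization of Hölder spaces, summing over dyadic $\delta$ gives (4.3) for $|z|\le1/8$. For larger $|z|$ it follows from the first bound.

*Step 3: large values.* In each block $3\le j\le N-2$, replace the $y_i$ one at a time by centered normal variables of variance
$$w_j=\mathbb E\big[y_i^2;\,|\xi_i|\le\sqrt{d_j}\big].$$
The truncation in $w_j$ is what makes a second moment sufficient.

Put $z=y_i\sqrt{R(i)}/\sigma_j$, and note that $\sqrt{R(i)}/\sigma_j\asymp d_j^{-1/2}$. On $\{|\xi_i|\le\sqrt{d_j}\}$ use the expansion in (4.3). On the complement, $|z|\ge c$, so $|H(z)-p-H_1z|\le C|z|^{q_1}p$. For the normal variable use the expansion throughout. The linear terms have mean zero, and the quadratic terms have equal means. With $\Theta(u)=\min(u^{5/2},u^{q_1})$, one replacement therefore changes the logarithm of the persistence probability by at most
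$$C\,\mathbb E\,\Theta\big(|\xi|/\sqrt{d_j}\big)+Cd_j^{-5/4}.$$
Block $j$ has $O(d_j)$ coefficients. Since $q_1<2<5/2$, summing geometric series gives
$$\sum_jd_j\,\Theta\big(|\xi|/\sqrt{d_j}\big)\le C\xi^2\min\Big\{1,\ \big(|\xi|/\sqrt{s\wedge t}\,\big)^{1/2}\Big\}.$$
By dominated convergence, the total change is $o(1)$.

Next couple these normal coefficients to Brownian integrals, as in Step 1. We arrive at a Gaussian chain with $\rho=1$ at both caps and $\rho=1+o(1)$ on the four outer blocks. On each other block,
$$\rho^2=\rho_j^2+w_j=\mathbb E\big[\xi^2;|\xi|\le\sqrt{d_j}\big]+O(d_j^{-1/4}).$$
The truncated second moment is monotone in $d_j$ and tends to one. Hence $\rho$ has total variation $o(1)$, and Lemma 3.2 completes the proof. ∎

## 5. Proof of Theorem 1.4

Take $n=\infty$, $L\equiv1$ and $J=[0,\infty)$. By [DM, Lemma 1.1], $Y^{(\alpha)}_t$ can be realized as a positive nonrandom multiple of
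$$\int_0^\infty x^rr^{\alpha/2}\,dW_r\qquad\text{at }x=\exp(-e^{-t}).$$
For large $t_0$, take the grid with $m_0=e^{t_0}$ and $m_N=e^{t_0+T}$. Let $B_0$ be the part of the integral over $(0,m_0]$ when $x\ge x_0$, and $+\infty$ when $x<x_0$. Let $B_{N+1}$ be the part over $(m_N,\infty)$ when $x\le x_N$, and $+\infty$ when $x>x_N$. Then $\{Q>0\}$ is the event that $Y^{(\alpha)}>0$ on $[t_0,t_0+T]$.

Property (C2) holds for $B_0$ by integration by parts. It holds for $B_{N+1}$ by continuing the grid and applying (2.1) and Lemma 2.1(a).

For (C3), note that $\mu_0\le C\mu_1$ when $x\ge x_0$. So for a suitable constant $A$, we have $F_1+A\mu_1>0$ with probability at least $1/2$. Lemma 2.1(b) and (2.3) then give $l_1\ge c$. The right end is symmetric.

Let $\Psi(T)$ be the logarithm of the persistence probability on an interval of length $T$. Apply Theorem 1.5 with left endpoints $t_0-h$ and $t_0$, and right endpoints $t_0+T$ and $t_0+T'$. By stationarity,
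$$|\nabla_h\Psi(T)-\nabla_h\Psi(T')|\le Ce^{-c\sqrt T}\qquad(0\le h\le1,\ T'\ge T).$$
By (3.2) and summation, $\Psi(T)=-\theta T+\log C_\alpha+O(e^{-c\sqrt T})$ for some $\theta$ and some $C_\alpha\in(0,\infty)$. The definition of $b_\alpha$ gives $\theta=b_\alpha$. ∎

## References

[DM] A. Dembo and S. Mukherjee. No zero-crossings for random polynomials and the heat equation. *Ann. Probab.* 43 (2015), 85–118.

[DPSZ] A. Dembo, B. Poonen, Q.-M. Shao and O. Zeitouni. Random polynomials having few or no real zeros. *J. Amer. Math. Soc.* 15 (2002), 857–892.

[FTZ] W. FitzGerald, R. Tribe and O. Zaboronski. Asymptotic expansions for a class of Fredholm Pfaffians and interacting particle systems. *Ann. Probab.* 50 (2022). arXiv:2107.14504.

[GM] P. Ghosal and S. Mukherjee. Universality of persistence of random polynomials. arXiv:2410.20714.

[Ke] H. Kesten. Scaling relations for 2D-percolation. *Comm. Math. Phys.* 109 (1987), 109–156.

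[La] G. F. Lawler. Hausdorff dimension of cut points for Brownian motion. *Electron. J. Probab.* 1 (1996), no. 2.

[PSc] M. Poplavskyi and G. Schehr. Exact persistence exponent for the 2D-diffusion equation and related Kac polynomials. *Phys. Rev. Lett.* 121 (2018), 150601.

[PSt] B. Poonen and M. Stoll. The Cassels–Tate pairing on polarized abelian varieties. *Ann. of Math.* 150 (1999), 1109–1149.

[Sa] A. I. Sakhanenko. Estimates in an invariance principle. *Trudy Inst. Mat. (Novosibirsk)* 5 (1985), 27–44.
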